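\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DC}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Pad}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Almost Single-Exponential Algorithms on Sets with Small Doubling:\\
Freiman's Theorem, Integer Programming and Subset Sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Randolph and W\k{e}grzycki showed that a binary integer program $\I$ whose $n$ columns have doubling constant $\DC$ can be decided in time $n^{O_\DC(1)}\cdot\poly(|\I|)$. We improve this to deterministic time $2^{O(\DC\log^2\DC)}\cdot\poly(|\I|)$, allowing a linear objective and variable bounds written in binary. The same bound follows for Subset Sum. For feasibility without upper bounds we obtain $2^{O(\DC)}\cdot\poly(|\I|)$.

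There are two ingredients. The first is Freiman's Theorem with the optimal exponent: a finite set $X\subseteq\Z^m$ with doubling constant $\DC$ lies in a progression of dimension $(2+o(1))\DC$ and volume $2^{(2+o(1))\DC}|X|$. The second is an algorithm for integer programming whose running time is polynomial in the number of short signed sums of columns. It also solves bounded programs with $m$ equations and coefficients at most $\Delta$ in time $2^{O(m\log^2m)}\Delta^{O(m)}\cdot\poly(|\I|)$, which refutes the ILP Hypothesis of Rohwedder and W\k{e}grzycki.
\end{abstract}

\section{Introduction}

The \emph{doubling constant} of a finite set $X$ in an abelian group is
\[
 \DC=\frac{|X+X|}{|X|}.
\]
It is below $2$ for an arithmetic progression and never exceeds $(|X|+1)/2$. Randolph and W\k{e}grzycki~\cite{RW24} proposed it as a parameter for problems about sums. Their Theorem~1.1 decides a binary integer linear program (ILP) in time $n^{O_\DC(1)}\cdot\poly(|\I|)$, where $\DC$ is the doubling constant of the column set. They asked whether Subset Sum is fixed-parameter tractable in $\DC$, and pointed out that even $2^{O(\DC)}n^{O(1)}$ might be possible. That is the natural limit: since $\DC\le n$, an exponent of $o(\DC)$ would solve every instance of Subset Sum in subexponential time.

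We come within a factor of $\log^2\DC$ in the exponent of this limit for bounded ILPs, and reach it for unbounded ones.

\subsection{Related Work}

\subparagraph*{Integer Linear Programming.}
For $m$ equations, coefficients at most $\Delta$ and bounded variables, Eisenbrand and Weismantel~\cite{EW20} gave an algorithm with parameter dependence $(m\Delta)^{O(m^2)}$. Chen, Mao and Zhang recently obtained $O_{m,\varepsilon}(\Delta^{m+\varepsilon})$ for feasibility~\cite{CMZa} and $O_{m,\varepsilon}(\Delta^{2m+\varepsilon})$ for optimization~\cite{CMZb}. These theorems treat $m$ as fixed. They therefore do not address the \emph{ILP Hypothesis} of Rohwedder and W\k{e}grzycki~\cite{RoW}, which says that time $2^{O(m^{2-\varepsilon})}\poly(n)$ is impossible for $\Delta=O(1)$. For $v$ variables, a $2^{O(v)}$ algorithm has just appeared~\cite{IP26}.

\subparagraph*{Subset Sum.}
Jin and Mao~\cite{JM26} and Chen, Mao and Zhang~\cite{CMZa} solve Subset Sum in time almost linear in the largest item. A set with small doubling can have arbitrarily large items. By~\cite[Theorem 1.2]{RW24}, fixed-parameter tractability in $\DC$ is instead equivalent to a $\Delta^{O(m)}\cdot O_m(\poly(|\I|))$ algorithm for \emph{Hyperplane-Constrained Binary ILP} (HBILP), where $Ax$ must lie on a given hyperplane. Dhar, Randolph and W\k{e}grzycki~\cite{DRW26} study polyhedral constraints on $Ax$. We could not consult their full text, and we claim no priority for fixed-parameter tractability as such. Our subject is the dependence on the parameter.

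\subparagraph*{Additive Combinatorics.}
Chang~\cite{Chang}, Schoen~\cite{Schoen} and Sanders~\cite{Sanders} reduced the volume in Freiman's Theorem to $\exp(\DC\log^{O(1)}\DC)|X|$. See Raghavan~\cite{Rag} for a recent improvement of the underlying covering theorem. Over $\F_2$, Green and Tao~\cite{GT} proved the sharp bound $2^{(2+o(1))\DC}|X|$ using compressions. To our knowledge, no bound of the form $2^{O(\DC)}|X|$ was known over the integers.

\subsection{Our Results}

\subparagraph*{Contribution 1: \emph{Freiman's Theorem with the Optimal Exponent.}}
We show that about $2\DC$ translates of a small generalized arithmetic progression (GAP) suffice to cover $X$.

\begin{theorem}\label{thm:freiman}
Let $0<\varepsilon\le1$ and let $X\subseteq\Z^m$ have doubling constant $\DC$. Then $X\subseteq Y+P$, where $|Y|\le(2+\varepsilon)\DC$ and $P$ is a symmetric GAP of dimension at most $D$ and volume at most $2^D|X|$, with
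\[
 D=O(\sqrt{\DC})\cdot(\varepsilon^{-1}\log\DC)^{O(1)}.
\]
In particular, $X$ lies in a GAP of dimension at most $(2+o(1))\DC$ and volume at most $2^{(2+o(1))\DC}|X|$, as $\DC\to\infty$.
\end{theorem}

The constant $2$ in the last two bounds is optimal. The standard basis of $\Z^m$ has $\DC=(m+1)/2$, and any GAP containing it has at least $m-1$ nontrivial dimensions.

\subparagraph*{Contribution 2: \emph{Integer Programming with Small Doubling.}}
Our main result strengthens~\cite[Theorem 1.1]{RW24}. Columns may repeat, and $\DC$ refers to the set of distinct columns.

\begin{theorem}\label{thm:main}
An ILP $\I$ of the form $\min\{c^Tx: Ax=b,\ \ell\le x\le u,\ x\in\Z^n\}$, with integer data and a column set of doubling constant $\DC$, can be solved deterministically in time $2^{O(\DC\log^2\DC)}\cdot\poly(|\I|)$.
\end{theorem}

The algorithm constructs no progression. Theorem~\ref{thm:freiman} is used only to bound its running time.

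\subparagraph*{Contribution 3: \emph{Subset Sum and Few Constraints.}}
Theorem~\ref{thm:main} applies to Subset Sum and Knapsack. The same algorithm also gives the following, which disproves the ILP Hypothesis.

\begin{theorem}\label{thm:few}
Bounded ILPs and HBILPs whose matrix has $m$ rows and entries of magnitude at most $\Delta$ can be solved deterministically in time $2^{O(m\log^2m)}\Delta^{O(m)}\cdot\poly(|\I|)$.
\end{theorem}

\subparagraph*{Contribution 4: \emph{Unbounded Subset Sum with Small Doubling.}}
Combining~\cite{RW24} with~\cite{IP26} solves Unbounded Subset Sum in time $n^{O_\DC(1)}$. We improve this to the natural limit.

\begin{theorem}\label{thm:unbounded}
If the column set of $A$ has doubling constant $\DC$, feasibility of $Ax=b$, $x\in\Z_{\ge0}^n$ can be decided deterministically in time $2^{O(\DC)}\cdot\poly(|\I|)$.
\end{theorem}

We do not achieve $2^{O(\DC)}$ with upper bounds on the variables. Our algorithm uses logarithmically many scales, each polynomially larger than the last, and this accounts for the two logarithms in Theorem~\ref{thm:main}.

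\subsection{Organization}

Section~\ref{sec:prelims} fixes notation. We prove Theorem~\ref{thm:freiman} in Section~\ref{sec:freiman} and Theorem~\ref{thm:main} in Section~\ref{sec:ilp}. Sections~\ref{sec:ss} and~\ref{sec:uss} treat Subset Sum and Unbounded Subset Sum.

\section{Preliminaries}\label{sec:prelims}

\noindent\textbf{Model.}
We count bit operations, and $|\I|$ is the binary length of the input. All implied constants are absolute, and $\log x$ means $\max\{1,\log_2x\}$.

\medskip\noindent\textbf{Sets and Vectors.}
We write $sX$ for the $s$-fold sumset of $X$. For $J\subseteq[n]$, we identify $\Z^J$ and $\R^J$ with the vectors supported on $J$, and $x_J$ is the restriction of $x$. We set
\[
 B_J(s)=\{g\in\Z^J:\norm{g}_1\le s\},\qquad B(s)=B_{[n]}(s).
\]

\noindent\textbf{Additive Combinatorics.}
A \emph{GAP} of dimension $d$ is a set $\{y_0+\sum_{i=1}^d l_iy_i\}$, where each $l_i$ ranges over an integer interval. Its \emph{volume} is the product of the sizes of the intervals, and it is \emph{proper} if this equals its cardinality. It is \emph{symmetric} if $y_0=0$ and the intervals are centered at $0$. If $P$ is a symmetric GAP, so is $sP$, with at most $s^d$ times the volume.

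A \emph{signed sum} has coefficients in $\{-1,0,1\}$. A family is \emph{dissociated} if no nontrivial signed sum of it vanishes. Every member of a finite family is a signed sum of any maximal dissociated subfamily.

\begin{lemma}[Pl\"unnecke--Ruzsa, see \cite{TV}]\label{lem:pr}
If $|X+X|\le\DC|X|$, then $|sX-tX|\le\DC^{s+t}|X|$.
\end{lemma}

\begin{lemma}[{Sanders \cite[Theorem 1.1]{Sanders}}]\label{lem:sanders}
If $X\subseteq\Z^m$ has doubling constant $\DC$, then $2X-2X$ contains a proper GAP of dimension $O(\log^6\DC)$ and size at least $2^{-O(\log^7\DC)}|X|$.
\end{lemma}

\noindent\textbf{Mixed-Integer Programs.}
We use the following as a subroutine.

\begin{lemma}[Lenstra \cite{Lenstra}, Kannan \cite{Kannan}]\label{lem:milp}
A mixed-integer linear program of length $L$ with $v$ integer variables can be solved deterministically in time $v^{O(v)}\poly(L)$.
\end{lemma}

\noindent\textbf{Growth of a Matrix.}
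Let $A$ have columns $a_1,\dots,a_n$. Its \emph{growth function} is
\[
 N(s)=|AB(s)|.
\]
The set $AB_J(s)$ can be listed by breadth-first search, with a shortest preimage of each element, in time polynomial in $N(s)$, $s$ and $|\I|$. Fix a large absolute constant $k_0$. Throughout, $k$ denotes the least integer $k\ge k_0$ with $N(k)<2^k$.

\begin{observation}\label{obs:k}
\begin{enumerate}
\item[(a)] A dissociated family of columns has fewer than $k$ members. In particular, this holds for a sequence in which no column is a signed sum of the earlier ones, or in which none is a signed sum of the later ones.
\item[(b)] $N(s)\le(2s+1)^k$ for all $s$, and $2^k=O(N(k))$.
\end{enumerate}
\end{observation}
\begin{proof}
The $2^k$ subset sums of $k$ columns lie in $AB(k)$, so two coincide. This proves (a). For (b), express all columns through a maximal dissociated family, and use the minimality of $k$.
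\end{proof}

\section{Freiman's Theorem with the Optimal Exponent}\label{sec:freiman}

Lemma~\ref{lem:sanders} yields a cover of $X$ by quasipolynomially many translates of a GAP. We repeatedly merge a constant fraction of these translates, adding only $O(\sqrt\DC)$ generators each time. The saving comes from a birthday argument, similar to the one Katz and Trevisan~\cite{KT} use for locally decodable codes: $\sqrt\DC$ generators supply $\DC$ differences.

\begin{lemma}[Merging Translates]\label{lem:merge}
Let $0<\theta\le1/4$ and $s=\lceil\sqrt\DC\rceil$. Suppose $X\subseteq Y+Q$, where $Y\subseteq X$, $Q$ is a symmetric GAP, and $M\coloneqq|Y|\ge2\DC/(1-\theta)^2$. Then
\[
 X\subseteq Y'+(4M+1)Q+Q_1,
\]
where $Y'\subseteq Y$, $|Y'|\le(1-\theta/60)M$, and $Q_1$ is the set of signed sums of at most $3s$ vectors.
\end{lemma}
\begin{proof}
Say that a vector $\delta$ \emph{links} $y\in Y$ if $y-y'-\delta\in4MQ$ for some $y'\in Y\setminus\{y\}$. It suffices to find $Q_1$ whose elements together link at least $\theta M/30$ points. Indeed, join distinct $y,y'\in Y$ when $y-y'\in4MQ+Q_1$. Take a spanning forest, and delete the larger color class from each tree that has an edge. At least half of the linked points' number are deleted, and each deleted point has a surviving neighbor.

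\medskip\noindent\textbf{Step 1: Popular differences.}
Start with the vector $0$. While some $\delta$ links at least $M/s$ points not yet linked, add it as a generator. This happens at most $s$ times. Let $U$ be the set of points still unlinked. If $|U|\le(1-\theta)M$ we are done, so assume otherwise. Then
\[
 w\coloneqq\lfloor(1-\theta)|U|/\DC\rfloor\ge2,\qquad w-1\ge\frac{w+1}{3}\ge\frac{M}{6\DC}.
\]

\noindent\textbf{Step 2: A subset with many representations.}
Start with $X'=X$. Call $(y,a)\in U\times X'$ \emph{thin} if $y+a$ has at most $w$ representations in $U+X'$, and \emph{thick} otherwise. While some $a\in X'$ is in more than $(1-\theta)|U|$ thin pairs, delete it and charge the sums of these pairs. Each sum is charged at most $w$ times, so there are at most $w\DC|X|\le(1-\theta)|U||X|$ charges. Thus the final $X'$ is nonempty, and each of its elements is in at least $\theta|U|$ thick pairs.

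For $i\ge1$, choose a maximal $Z_i\subseteq X'$ in which no two distinct elements differ by an element of $2^iQ$. Since $1\le|Z_i|\le M$, there is an $i$ with $\mu\coloneqq2^i\le2M$ and $|Z_{i+1}|\ge|Z_i|/2$. Put $H=Z_{i+1}$ and $V=Z_i$. By maximality, $X'\subseteq V+\mu Q$.

\medskip\noindent\textbf{Step 3: A graph for each unlinked point.}
For $a\in X$, fix $\hat a\in Y$ with $a\in\hat a+Q$. For $y\in U$ we define a bipartite graph $G_y$ between $H$ and $V$. For each $a\in H$ with $(y,a)$ thick, choose $w-1$ points $y'\in U\setminus\{y,\hat a\}$ with $y+a-y'\in X'$. For each of them, choose $a'\in V$ with
\begin{equation}\label{eq:edge}
 y+a-y'-a'\in\mu Q,
\end{equation}
and add the edge $(a,a')$ with label $y'$.

Two labels at $a$ lead to different vertices $a'$. Otherwise they would differ by an element of $2\mu Q$ and be linked by $0$. So every $a\in H$ has degree $0$ or $w-1$.

Two edges at $a'$ have different labels. Otherwise their ends in $H$ would differ by an element of $2\mu Q$. Moreover, \eqref{eq:edge} gives $y'-\hat a-(y-a')\in(\mu+1)Q$, so the single vector $y-a'$ links all these labels. By Step~1, every $a'\in V$ has degree below $M/s$.

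\medskip\noindent\textbf{Step 4: Sampling.}
Draw $a_1,\dots,a_s\in H$ and $a'_1,\dots,a'_s\in V$ uniformly and independently, and add them as generators. If $(a_i,a'_j)$ is an edge of $G_y$, then $a'_j-a_i$ links $y$ by~\eqref{eq:edge}. Let $Z$ count such pairs $(i,j)$, and let $p_y$ be the fraction of $a\in H$ with $(y,a)$ thick. Then $\E Z=p_y\gamma$, where
\[
 \gamma\coloneqq\frac{s^2(w-1)}{|V|}\ge\frac{M}{6|V|}\ge\frac16 .
\]
Conditioned on one given pair being an edge, the expectation of $Z$ is at most
\[
 1+\frac{s(w-1)}{|V|}+\frac{s\cdot M/s}{|H|}+\gamma\le6\gamma+\gamma+12\gamma+\gamma=20\gamma .
\]
Hence $\E Z^2\le20\gamma\,\E Z$, and Cauchy--Schwarz gives $\Pr[Z>0]\ge p_y/20$. The average of $p_y$ over $U$ is at least $\theta$. So some sample links at least $\theta|U|/20\ge\theta M/30$ points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:freiman}]
Let $P_0$ be the GAP from Lemma~\ref{lem:sanders}, and choose a maximal $Y_0\subseteq X$ whose translates $y+P_0$ are disjoint. They lie in $3X-2X$, so $M_0\coloneqq|Y_0|\le2^{O(\log^7\DC)}$ by Lemma~\ref{lem:pr}. By maximality $X\subseteq Y_0+(P_0-P_0)$. Here $P_0-P_0$ is a symmetric GAP of dimension $O(\log^6\DC)$ and volume at most $2^{O(\log^6\DC)}\DC^4|X|$.

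Apply Lemma~\ref{lem:merge} with $\theta=\varepsilon/8$ as long as possible. After at most $\rho=O(\varepsilon^{-1}\log M_0)$ rounds, fewer than $2\DC/(1-\theta)^2\le(2+\varepsilon)\DC$ translates remain. The dimension never exceeds $d=O(\log^6\DC)+3s\rho$, and each round multiplies the volume by at most $(5M_0)^d3^{3s}$. This gives the bound on $D$.

For the last assertion, take $\varepsilon=1/\log\DC$ and add each point of $Y$ as a generator with coefficient in $\{0,1\}$.
\end{proof}

\begin{corollary}\label{cor:growth}
If the column set of $A$ has doubling constant $\DC$, then
\[
 N(s)\le(2+s/\DC)^{O(\DC)}\,n\quad\text{for all }s\ge1,\qquad\text{and}\qquad k=O(\DC+\log n).
\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:freiman} with $\varepsilon=1$ and put $v=\lfloor3\DC\rfloor$. Each element of $AB(s)$ is an integer combination of $Y$ of $\ell_1$-norm at most $s$, plus an element of $sP$. So $N(s)\le2^v\binom{s+v}{v}(2s)^Dn$. The first bound follows because $(2s)^D\le(2\DC)^D(1+s/\DC)^D$ and $D\log(2\DC)=O(\DC)$. It is at most $2^{s/2}n$ once $s/\DC$ exceeds a constant, which gives the second.
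\end{proof}

\section{Integer Programming with Small Doubling}\label{sec:ilp}

After shifting the variables, binary search on the objective and on the bounds reduces Theorem~\ref{thm:main} to the following problem, with the same matrix.

\begin{center}\fbox{\parbox{0.92\textwidth}{\textbf{Bounded ILP}\\
\textbf{In:} $A\in\Z^{m\times n}$, $b\in\Z^m$, $c\in\Z^n$, $u\in\Z_{\ge0}^n$ and $\beta\in\Z$.\\
\textbf{Out:} Whether there is a \emph{solution}, that is, $z\in\Z^n$ with $Az=b$, $0\le z\le u$ and $c^Tz\le\beta$.}}\end{center}

\begin{theorem}\label{thm:general}
For every matrix $A$, Bounded ILP can be decided deterministically in time polynomial in $|\I|$ and $N(k^{O(\log k)})$.
\end{theorem}

The algorithm keeps a set $J$ of undecided variables and a list $E$ of assignments to the others. One round consists of four steps.
\begin{itemize}
\item \emph{Step 1}: Guess residues of the solution, so that relaxed solutions can be averaged.
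\item \emph{Step 2}: Split $E$ into clusters of small diameter, and guess the cluster.
\item \emph{Step 3}: Measure how far relaxed solutions can move. Accept if there is enough room to round.
\item \emph{Step 4}: Otherwise, remove variables that can move only a little from $J$, and extend $E$.
\end{itemize}
The alternative between rounding with a reserve and fixing variables also underlies~\cite{CMZa,CMZb,JM26}, which build on~\cite{CFP}. Guessing residues is used in~\cite{DER}. The clustering is Awerbuch's ball growing~\cite{Awerbuch}, and the choice of scale in Step~4 resembles Seymour's~\cite{Seymour}.

There can be about $k$ rounds or more, so we cannot afford to lose a factor $2^{\Omega(k)}$ in each. We avoid this by measuring movement at many scales. At one of them, the growth of $E$ is paid for by the shrinking of $J$.

\subsection{Subproblems}

Fix a prime $r$ with $k^2\le r\le2k^2$, and set
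\[
 T=\lceil\log r\rceil,\qquad R_t=r^{11(T+t)}\quad(0\le t\le T),\qquad N_*=N(2R_T).
\]
Then $R_T=k^{O(\log k)}$. Since $k_0$ is large, Observation~\ref{obs:k} gives
\begin{equation}\label{eq:large}
 5(T+1)k\le r,\qquad N_*^2\le2^{r/4}.
\end{equation}
A \emph{short relation} is a vector $g\in B(r^4)$ with $Ag=0$. A \emph{subproblem} at depth $i$ consists of
\begin{itemize}
\item sets $[n]\supseteq J=I_0\supseteq I_1\supseteq\dots\supseteq I_T$ and an integer reference vector $0\le\zeta\le u$;
\item linear forms $f_1,\dots,f_q:\Z^n\to\F_r$, which define $\psi(x)=(Ax,f_1(x),\dots,f_q(x))$, and a target $b^*\in\{b\}\times\F_r^q$;
\item a nonempty list $E$ of vectors $e\in\Z^{[n]\setminus J}$ with $0\le e\le u$ and distinct values $\psi(e)$.
\end{itemize}
It is \emph{valid} if some solution $z$ satisfies $\psi(z)=b^*$, $z_{[n]\setminus J}\in E$, and
\begin{equation}\label{eq:valid}
 \norm{(z-\zeta)_{J\setminus I_t}}_1\le i\,rR_t\qquad\text{for all }t.
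\end{equation}
Its \emph{padding} is the symmetric set
\[
 \Pad=\sum_{t=0}^T\psi B_{I_t}\big((r-i)R_t/r^6\big).
\]
The root has $i=q=0$, $I_t=[n]$ for all $t$, $\zeta=0$ and $E=\{0\}$. It is valid whenever a solution exists.

We maintain two further invariants, verified in Lemma~\ref{lem:complete}: $i<r$, and $E$ lies in a translate of $B(R_T)$. Thus $\psi E+\Pad$ lies in a translate of $\psi B(2R_T)$.

\subsection{One Round of the Algorithm}

\noindent\textbf{Step 1: Residues.}
Consider the linear forms $\Z^J\to\F_r$ that vanish on all short relations supported on $J$. While one of them is not a combination of the restrictions of $f_1,\dots,f_q$, extend it by zero, append it to $\psi$, and branch on its $r$ possible target values.

\begin{lemma}\label{lem:forms}
We always have $q<5k$ and $r^q\le N_*$. Hence $|\psi B(2R_T)|\le N_*^2\le2^{r/4}$.
\end{lemma}
\begin{proof}
By considering only the first $5k$ forms, we may assume $q\le5k\le r$. Let $J_l$ be the set $J$ when $f_l$ was added. There is $g_l\in\Z^{J_l}$ with $f_l(g_l)=1$ and $f_1(g_l)=\dots=f_{l-1}(g_l)=0$. These are $l$ equations over $\F_r$, so we can take $g_l$ with at most $l$ nonzero entries, all in $[0,r)$.

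The $r^q$ combinations $\sum_l\lambda_lg_l$ with $0\le\lambda_l<r$, and their differences, lie in $B(r^4)$. Suppose two have the same image under $A$, and let $l$ be the first index where their coefficients differ. Their difference is a short relation supported on $J_l$ on which $f_l$ does not vanish, a contradiction. So $r^q\le N(r^4)\le(2r^4+1)^k<r^{5k}$.
\end{proof}

\noindent\textbf{Step 2: Clustering.}
Partition $E$ as follows and branch on the cluster.

\begin{lemma}\label{lem:cluster}
$E$ can be partitioned into clusters $E'$ with
\[
 \sum_{E'}|\psi E'+\Pad|\le(1+1/r)\,|\psi E+\Pad|,
\]
such that each $E'$ contains an element $e_0$ with $\psi E'\subseteq\psi(e_0)+r^2\Pad$.
\end{lemma}
\begin{proof}
Pick $e_0\in E$ and let $E_l=\{e\in E:\psi(e-e_0)\in2l\Pad\}$. Take the least $l\ge0$ with $|\psi E_{l+1}+\Pad|\le(1+1/r)|\psi E_l+\Pad|$. Then $(1+1/r)^l\le2^{r/4}$, so $l\le r^2/4$. Output $E_{l+1}$ and repeat on the remaining elements. The set $\psi E_l+\Pad$ is disjoint from $\psi(E\setminus E_{l+1})+\Pad$, which gives the bound on the sum.
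\end{proof}

From now on $E$ denotes the chosen cluster. For each $e\in E$, fix
\begin{equation}\label{eq:v}
 v_e=\sum_{t=0}^Tv_{e,t},\qquad v_{e,t}\in B_{I_t}(R_t/r^3),\qquad\psi(v_e)=\psi(e-e_0).
\end{equation}

\noindent\textbf{Step 3: Relaxation.}
Let $W\subseteq\R^J$ be the real span of the short relations supported on $J$, and let $\Y=\{y\in\Z^J:\psi(y+e_0)=b^*\}$. Let $\M$ be the set of $x\in\R^J$ with $0\le x\le u$ for which some probability vector $\lambda$ on $E$ satisfies
\begin{equation}\label{eq:M}
 x+\sum_e\lambda_ev_e\in\Y+W,\qquad c^Tx+\sum_e\lambda_e\,c^Te\le\beta .
\end{equation}
If $\M$ is empty, discard the subproblem.

The rank of the short relations over $\R$ is at least their rank over $\F_r$. So, by Step~1, $W$ has codimension at most $q$. The image of $\Y$ in $\R^J/W$ is therefore empty or a coset of a lattice of rank at most $q$. Thus linear optimization over $\M$ is a mixed-integer program with at most $q$ integer variables.

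Call $x$ \emph{basic} if at most $5k$ of its coordinates lie strictly between their bounds. An optimizer $x$ can be replaced by a basic one: take an optimal vertex of the polytope $\{x'\in x+W:0\le x'\le u,\ c^Tx'\le c^Tx\}\subseteq\M$. Fix a basic $x^0\in\M$. For any $S\subseteq J$, we can find a basic maximizer of $\norm{(x-x^0)_S}_1$ over $\M$ by trying at most $2^{5k}$ sign patterns.

We view variable $j\in J$ as the sum of $u_j$ \emph{copies} with values in $[0,1]$, each with column $a_j$. Let $\pi$ be the map that adds up the copies of each variable. A point $x$ gives the $l$th copy of $j$ the value $\min\{1,\max\{0,x_j-l+1\}\}$. A copy is \emph{flipped by $x$} if it has value $0$ in one of $x,x^0$ and value $1$ in the other. A \emph{switch} for $\tau\in J$ is a $\{-1,0,1\}$-vector $g$ on the copies, with fewer than $k$ nonzero entries, such that $A\pi g=a_\tau$.

\begin{lemma}\label{lem:switch}
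For each $t$ we can find $\Theta_t\subseteq J$ with $|\Theta_t|<k$ and points $x^{t,\tau}\in\M$, for $\tau\in\Theta_t$, such that
\begin{enumerate}
\item[(a)] each $\tau\in\Theta_t$ has $R_t$ switches with disjoint supports, consisting of copies flipped by $x^{t,\tau}$;
\item[(b)] with $F_t=\{j\in J:a_j\in AB_{\Theta_t}(k)\}$, every $x\in\M$ has $\norm{(x-x^0)_{J\setminus F_t}}_1\le2kR_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $\Theta_t=\emptyset$. If (b) fails, it fails for a basic $x$, which flips at least $2kR_t-10k\ge kR_t$ copies of variables outside $F_t$. Take $kR_t$ of these copies, and remove a maximal dissociated subfamily $R_t$ times. Some copy remains, say of variable $\tau$. Its column is a signed sum of each removed subfamily, which gives the switches. Add $\tau$ to $\Theta_t$, set $x^{t,\tau}=x$, and repeat. Each new $\tau$ lies outside the current $F_t$, so Observation~\ref{obs:k}(a) bounds the number of repetitions.
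\end{proof}

Put $I'_t=I_t\cap F_0\cap\dots\cap F_t$. The algorithm \emph{accepts} if
\begin{equation}\label{eq:accept}
 a_j\in AB_{I'_t}(k)\qquad\text{for all $t$ and all }j\in I_t .
\end{equation}

\noindent\textbf{Step 4: Fixing variables.}
Otherwise, reset $\zeta_j=\lfloor x_j^0\rfloor$ for all $j\in\bigcup_t(I_t\setminus I'_t)$. For each $t$, choose a maximal set
\[
 S_t\subseteq\psi B_J(rR_0)
\]
in which no two distinct elements differ by an element of $\psi B_{I'_t}(2r^2R_0)$. Choose $h<T$ with
\begin{equation}\label{eq:scale}
 |S_{h+1}|\le|S_h|^2 .
\end{equation}
Such an $h$ exists. Otherwise $|S_1|\ge2$ and $|S_T|\ge2^{2^{T-1}}\ge2^{r/2}$, contrary to Lemma~\ref{lem:forms}.

The next subproblem has depth $i+1$, undecided set $J'=I'_h$, and nested sets $I'_t\cap J'$. Its list keeps one cheapest vector for each $\psi$-value among
\[
 \{e+w:\ e\in E,\ w\in\Z^{J\setminus J'},\ 0\le w\le u,\ \norm{w-\zeta_{J\setminus J'}}_1\le r^2R_h\}.
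\]
The algorithm answers YES if some branch accepts, and NO otherwise.

\subsection{Correctness}

\begin{lemma}\label{lem:complete}
Every branch has at most $r$ rounds, and $E$ always lies in a translate of $B(R_T)$. If a solution exists, some branch accepts.
\end{lemma}
\begin{proof}
A round that reaches Step~4 has a pair $(t,j)$ violating~\eqref{eq:accept}. All later violations for the same $t$ use indices in $I'_t$. Among any $k$ such columns, none would be a signed sum of the later ones. So each $t$ occurs fewer than $k$ times, and there are at most $(T+1)k\le r$ rounds. Each round increases the radius of $E$ by at most $r^2R_{T-1}\le R_T/r$.

Now let $z$ witness the validity of a subproblem. It remains a witness in some branch of Steps~1 and~2. There $z_J\in\M$, with $\lambda$ concentrated on $z_{[n]\setminus J}$, so this branch is not discarded.

Suppose it reaches Step~4, and let $j\in J\setminus I'_t$. If $\zeta_j$ was not reset, then $j\notin I_t$. If it was reset, then $j\notin F_{t'}$ for some $t'\le t$, because the sets $I_t$ are nested. By Lemma~\ref{lem:switch}(b), the new reference vector satisfies
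\[
 \norm{(z-\zeta)_{J\setminus I'_t}}_1\le i\,rR_t+\sum_{t'\le t}2kR_{t'}+5k\le(i+1)rR_t\le r^2R_t .
\]
This gives~\eqref{eq:valid} at depth $i+1$. It also shows that $z_{[n]\setminus J'}$ is a candidate for the new list. Replacing this part of $z$ by the retained vector with the same $\psi$-value gives a witness for the next subproblem. Since the depth is bounded, some valid branch accepts.
\end{proof}

\begin{lemma}\label{lem:sound}
If some branch accepts, a solution exists.
\end{lemma}
\begin{proof}
By~\eqref{eq:accept}, $a_j\in AB_{\Theta_t}(k^2)$ for every $j\in I_t$. So there are linear maps $\sigma_t:\R^{I_t}\to\R^{\Theta_t}$ with $A\sigma_tv=Av$ that send unit vectors into $B(r)$. We take $\sigma\coloneqq\sigma_0$, which is defined on all of $\R^J$, to be the identity on $\R^{\Theta_0}$.

\medskip\noindent\textbf{Averaging.}
Let $y,y'\in\Y$. By Step~1, every form over $\F_r$ that vanishes on the short relations in $\Z^J$ vanishes on $y'-y$. So $y'-y=w+rg$, where $w$ is an integer combination of these relations and $g\in\Z^J$. It follows that $Ag=0$. Hence the average of any $r$ points of $\Y+W$ lies in $\bar y+W$ for some $\bar y\in\Z^J$ with $A(\bar y+e_0)=b$.

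List $x^0$ and all points $x^{t,\tau}$, repeating $x^0$ until there are $r$ points. Let $\bar\xi$ be the average of their vectors on the copies, and let $\lambda$ be the average of their probability vectors. Then
\[
 \pi\bar\xi+\sum_e\lambda_ev_e\in\bar y+W,\qquad c^T\pi\bar\xi+\sum_e\lambda_e\,c^Te\le\beta .
\]
Every copy used by a switch of Lemma~\ref{lem:switch} has value in $[1/r,1-1/r]$.

\medskip\noindent\textbf{Choosing one element of $E$.}
Let $g_{t,\tau,l}$, for $1\le l\le R_t$, be the switches for $\tau\in\Theta_t$. For $v\in\R^{I_t}$ define
\[
 G_tv=\frac1{R_t}\sum_{l=1}^{R_t}\sum_{\tau\in\Theta_t}(\sigma_tv)_\tau\,g_{t,\tau,l}.
\]
Disjointness gives $\norm{G_tv}_\infty\le r\norm{v}_1/R_t$. Also $v-\pi G_tv\in W$, since for a unit vector $v$ this is an average of relations of norm at most $1+rk$. Put
\[
 \xi^e=\bar\xi+\sum_tG_t\Big(\sum_{e'}\lambda_{e'}v_{e',t}-v_{e,t}\Big).
\]
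Only copies in switches change, and by~\eqref{eq:v} each changes by at most $2(T+1)/r^2\le1/(2r)$. Moreover, $\pi\xi^e+v_e\in\bar y+W$ and $\sum_e\lambda_e\xi^e=\bar\xi$. We can therefore fix $e$ such that $\xi=\xi^e$ and $y=\bar y-v_e\in\Z^J$ satisfy
\begin{equation}\label{eq:xi}
 \pi\xi\in y+W,\qquad A(y+e)=b,\qquad c^T(\pi\xi+e)\le\beta .
\end{equation}
All entries of $\xi$ lie in $[0,1]$, and those in switches lie in $[1/(2r),1-1/(2r)]$.

\medskip\noindent\textbf{Preparing a reserve.}
Select $R_0/r$ switches for each $\tau\in\Theta_0$ so that all selected switches have disjoint supports. A greedy choice works, because each selected switch blocks fewer than $k$ switches of any other $\tau$, and $|\Theta_0|<k\le\sqrt r$.

Consider vectors $\eta$ on the copies, together with a number $\alpha_g\in[0,1]$ for each selected switch $g$. Require the entries of $\eta$ on the support of $g$ to lie in $[\alpha_g/2,1-\alpha_g/2]$, and all other entries to lie in $[0,1]$. This defines a product of intervals and pyramids. At the apex of a pyramid, $\alpha_g=1$ and all entries are $1/2$. At its other vertices, $\alpha_g=0$ and all entries are integral. Impose the equations
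\[
 \sigma\pi\eta=\sigma\pi\xi,\qquad\sum_{g\text{ selected for }\tau}\alpha_g=R_0/r^2\quad(\tau\in\Theta_0).
\]
The point $\eta=\xi$, $\alpha_g=1/r$ is feasible. Let $(\eta,\alpha)$ be a vertex minimizing $c^T\pi\eta$. There are fewer than $2k$ equations, so fewer than $2k$ factors of the product are not at a vertex. Call a switch \emph{active} if its factor is at the apex. Each $\tau$ has $n_\tau\ge R_0/r^2-2k\ge2r^7$ active switches, and at most $2k^2\le2r$ entries outside the active switches are fractional.

\medskip\noindent\textbf{Rounding.}
Round these fractional entries at random, preserving their expectations. On each active switch $g$, put $1$ where $g$ is negative and $0$ where $g$ is positive. Call the resulting binary vector $\eta'$. Adding any set of active switches to $\eta'$ keeps it binary, and $\E\eta'=\eta-\frac12\sum_{g\text{ active}}g$.

Let $\omega=\sigma(y-\pi\eta')\in\Z^{\Theta_0}$ and $\delta=\sigma\pi(\E\eta'-\eta')$. Then $\E\delta=0$ and $\norm{\delta}_1\le2r^2$. If $g$ is a switch for $\tau$, then $\pi g$ differs from the $\tau$th unit vector by a short relation. Together with~\eqref{eq:xi}, this gives
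\[
 \omega=(n_\tau/2)_{\tau\in\Theta_0}+\delta+\sum_l\theta_lw_l
\]
for some real numbers $\theta_l$, where $(w_l)$ is a basis of $\sigma(W)$. We choose this basis among the images of short relations. It has fewer than $k$ vectors, each integral, of norm at most $r^5$, and with $Aw_l=0$.

Given $\eta'$, round each $\theta_l$ to a neighboring integer $\theta'_l$, preserving its expectation, and put $\mu=\omega-\sum_l\theta'_lw_l$. Then $\mu$ is integral and
\[
 A\mu=A(y-\pi\eta'),\qquad\E\mu_\tau=n_\tau/2,\qquad|\mu_\tau-n_\tau/2|\le2r^2+kr^5\le n_\tau/2 .
\]
For each $\tau$, add a uniformly random set of $\mu_\tau$ of its active switches to $\eta'$. The result $\eta''$ is binary and always satisfies $A(\pi\eta''+e)=b$. Each active switch is added with probability $1/2$, so $\E\eta''=\eta$. Some outcome therefore has $c^T\pi\eta''\le c^T\pi\eta\le c^T\pi\xi$, and then $\pi\eta''+e$ is a solution.
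\end{proof}

\subsection{Running Time}

The next lemma bounds the cost of Step~4, and the one after it shows that these costs telescope.

\begin{lemma}\label{lem:cost}
Step~4 multiplies $|\psi E+\Pad|$ by at most $|S_h|^4$.
\end{lemma}
\begin{proof}
Let $g\in B_J(r^2R_h)$. Among the $\psi$-images of the unit vectors in $\Z^J$, a maximal dissociated family has fewer than $r$ members, since $|\psi B(r)|<2^r$. So $\psi(g)=\psi(g')$ for some $g'\in\Z^J$ with fewer than $r$ nonzero entries, each of magnitude at most $r^2R_h$.

Let $\mu=r^2R_h/R_0$, an integer in $[1,R_0]$. Division with remainder gives $g'=\mu g_1+g_0$ with $g_0,g_1\in B_J(rR_0)$. By maximality, $\psi(g_0)$ and $\psi(g_1)$ lie in $S_{h+1}+\psi B_{I'_{h+1}}(2r^2R_0)$. Also
\[
 (\mu+1)\,2r^2R_0\le4r^4R_h\le R_{h+1}/r^6 .
\]
Thus $\psi B_J(r^2R_h)$ is covered by $|S_{h+1}|^2$ translates of $\psi B_{I_{h+1}}(R_{h+1}/r^6)$. The sum of this last set and the new padding lies in the old padding, because the depth increases by one and the sets $I_t$ only shrink. The new list lies in a translate of $E+B_J(r^2R_h)$, so~\eqref{eq:scale} finishes the proof.
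\end{proof}

\begin{lemma}\label{lem:telescope}
Along any branch, the product $\Pi$ of the numbers $|S_h|$ chosen in Step~4 is at most $N_*^2$.
\end{lemma}
\begin{proof}
In each round, fix a preimage in $B_J(rR_0)$ of each element of $S_h$. Choose one preimage per round and add them. The sum lies in $B(r^2R_0)$.

Suppose two different choices have the same image under the final $\psi$, and hence under every earlier $\psi$. Consider the first round in which they differ. The later terms are supported on that round's set $I'_h$, and their total difference has norm at most $2r^2R_0$. This contradicts the separation of $S_h$. So the $\Pi$ images are distinct, and Lemma~\ref{lem:forms} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Correctness follows from Lemmas~\ref{lem:complete} and~\ref{lem:sound}. To count subproblems, give each the weight
\[
 \frac{|\psi E+\Pad|}{r^{2q}\,\Pi^4}\ \ge\ N_*^{-10},
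\]
where $\Pi$ is taken over the rounds so far. The root has weight at most $N_*$. Adding a form creates $r$ branches and multiplies each numerator by at most $r$, so it does not increase the total weight. Step~2 multiplies the total by at most $1+1/r$. Step~4 does not increase it, by Lemma~\ref{lem:cost}. Hence there are at most $3N_*^{11}$ subproblems after any given step at any given depth.

It remains to implement a round in time polynomial in $N_*$ and $|\I|$. By Observation~\ref{obs:k}(b), both $2^k$ and $R_T$ are $O(N_*)$. All sets in Steps~2 and~4 lie in translates of $\psi B(2R_T)$, and can be listed with preimages by repeated addition. The new list is computed by dynamic programming over $J\setminus J'$, whose states record the $\psi$-value and the $\ell_1$-budget used.

For Step~1 and for $W$, we need generators of the group spanned by the short relations in $\Z^J$. Let $\mathrm{rep}(a)$ be a shortest preimage of $a\in AB_J(r^4)$, and let $\mathbf 1_j$ be the $j$th unit vector. Use those vectors $\mathrm{rep}(a)\pm\mathbf 1_j-\mathrm{rep}(a\pm a_j)$ that are short relations. They suffice: a short relation is a closed walk from $0$ of length at most $r^4$, the vectors belonging to its steps are short, and their sum is the relation. The remaining linear algebra and lattice computations take polynomial time.

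Finally, Step~3 solves $2^{O(k)}$ mixed-integer programs. By Lemma~\ref{lem:milp}, each takes polynomial time multiplied by $q^{O(q)}\le r^{O(q)}\le N_*^{O(1)}$. Lemma~\ref{lem:switch} lists only $kR_t$ copies at a time, and each test of dissociativity examines at most $3^k$ sums.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:growth}, $N(k^{O(\log k)})\le2^{O(\DC\log^2k)}n$ with $k=O(\DC+\log n)$. If $\log n\le\DC^2$, then $\log k=O(\log\DC)$. Otherwise $\DC<\sqrt{\log n}$, and $\DC\log^2k=O(\log n)$. In both cases Theorem~\ref{thm:general} gives the stated time.
\end{proof}

\section{Subset Sum with Small Doubling}\label{sec:ss}

\begin{corollary}
Subset Sum, and Knapsack with arbitrary profits, can be solved deterministically in time $2^{O(\DC\log^2\DC)}\cdot\poly(|\I|)$ when the set of weights has doubling constant $\DC$.
\end{corollary}
\begin{proof}
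Subset Sum is a binary ILP with one equation. For Knapsack, add a bounded slack variable. One additional column increases the doubling constant by at most $1$.
\end{proof}

An HBILP asks for $x\in\{0,1\}^n$ with $\langle Ax,w\rangle=t$, where the integer vector $w$ may have arbitrarily large entries. Theorem~\ref{thm:general} applies to it directly.

\begin{proof}[Proof of Theorem~\ref{thm:few}]
The matrix $A$ has $N(s)\le(2s\Delta+1)^m$. The same bound holds for the one-row matrix $w^TA$, since a linear map cannot increase the number of sums. In either case $k=O(m\log(2m\Delta))$, so $\log^2k=O(\log^2m+\log_2\Delta)$. Therefore
\[
 N(k^{O(\log k)})\le2^{O(m\log^2k)}\Delta^m\le2^{O(m\log^2m)}\Delta^{O(m)}.\qedhere
\]
\end{proof}

By~\cite[Theorem 1]{RoW}, this also gives $2^{O(m^{2-\varepsilon})}\poly(n)$ algorithms, for some $\varepsilon>0$, for binary Closest String, Discrepancy Minimization, Set Multi-Cover and Set Multi-Packing, with the parameter $m$ defined there.

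\section{Unbounded Subset Sum with Small Doubling}\label{sec:uss}

Unbounded Subset Sum is the case of Theorem~\ref{thm:unbounded} with one equation. We enumerate supports as in~\cite[Section 6]{RW24}, following~\cite{ES}, and count them with Corollary~\ref{cor:growth}. This is the only place where we use the following result.

\begin{lemma}[\cite{IP26}]\label{lem:single}
Feasibility of an ILP of length $L$ with $v$ variables can be decided deterministically in time $2^{O(v)}\poly(L)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:unbounded}]
Order $\Z_{\ge0}^n$ first by $\ell_1$-norm and then lexicographically. Call $x$ \emph{minimal} if it is the first vector with image $Ax$. If $x$ is minimal and $0\le y\le x$, then $y$ is minimal, since replacing $y$ by an earlier vector would improve $x$.

A feasible instance has a minimal solution $z$. All binary vectors below $z$ are minimal, so their images are distinct. The columns in the support of $z$ are therefore dissociated. Hence the indicator vector of this support is minimal and has norm below $k$.

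There are at most $N(k)<2^k$ minimal vectors of norm at most $k$. We list them in order of norm. At each stage, add every unit vector to the vectors of the previous norm, and keep the first candidate for each new image. For each listed vector, apply Lemma~\ref{lem:single} to the variables in its support. The total time is $2^{O(k)}\poly(|\I|)$, and $k=O(\DC+\log n)$ by Corollary~\ref{cor:growth}.
\end{proof}

\end{document}
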